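# Smooth null infinity for self-gravitating massive fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Einstein equations coupled to a Klein–Gordon field of positive mass preserve the smoothness of conformal null infinity. Smooth hyperboloidal data of any size develop a piece of $C^\infty$ null infinity, at which the scalar field vanishes to infinite order. For small data, the development and its null infinity are future complete. As a corollary, small Cauchy data that are Schwarzschild outside a ball evolve into asymptotically simple spacetimes. This extends theorems of Friedrich and of Chruściel–Delay to a matter model whose conformal field equations are singular. Our main tool is a gauge built on proper time, in which the conformal factor is prescribed and the massive field can exchange boost regularity for decay.

**Contents.** 1. Introduction. 2. The proper-time compactification. 3. Boosts and commutators. 4. Propagation along null infinity. 5. From tangential regularity to smoothness. 6. Proofs of main theorems.

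## 1. Introduction

This paper concerns the behavior at null infinity of solutions $(\hat g,\phi)$ of the Einstein–Klein–Gordon equations in $3+1$ dimensions,
$$\operatorname{Ric}(\hat g)=d\phi\otimes d\phi+\tfrac12m^2\phi^2\hat g,\qquad \Box\phi=m^2\phi. \tag{1.1}$$
Here $m>0$ is fixed, the signature is $(-+++)$, and $\Box=\hat\nabla^a\hat\nabla_a$. Following Penrose [Pen65], we say that a solution has a *smooth null infinity* if a boundary $\mathscr I$, with a defining function $\Omega$, can be attached so that

- $g=\Omega^2\hat g$ extends to a $C^\infty$ Lorentzian metric for which $\mathscr I$ is null, and
- $\Omega^{-1}$ times the Weyl tensor extends smoothly, so that Sachs peeling holds.

The solution is *asymptotically simple* if, in addition, every null geodesic has a past and a future endpoint on $\mathscr I$.

In vacuum, Friedrich proved that smooth hyperboloidal data develop a smooth piece of $\mathscr I$ [Fri83], and a future complete one if the data are small [Fri86]. Chruściel–Delay [CD02] and Corvino [Cor07] deduced that nontrivial asymptotically simple solutions exist; see Nützi [Nüt25] for a recent extension. Friedrich's method also covers Maxwell and Yang–Mills fields [Fri91] and massless scalar fields [Hüb95]. It does not cover (1.1), as discussed in [Fri14, §2.1].

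Minkowski space is known to be stable under (1.1), by work of LeFloch–Ma [LM17, LM24], Wang [Wan20] and Ionescu–Pausader [IP22]. For the asymptotics of these solutions, [IP22] proves weak peeling estimates and constructs a Bondi energy, and Ma–Wu–Zhang [MWZ26] study the radiation field of the metric trace. These results do not provide a smooth conformal boundary. To our knowledge, its existence for dynamical solutions of (1.1) has been open, even for a short interval of retarded time.

Our main theorems are in §1.2. We first state a consequence that involves only the usual Cauchy problem.

**Theorem 1.** *There are $k\in\mathbb N$ and $\varepsilon>0$ with the following property. Consider smooth initial data for (1.1) on $\mathbb R^3$ that agree outside the unit ball with a static Schwarzschild slice with vanishing scalar field, and that are $\varepsilon$-close to the trivial data in $C^k$ on the ball of radius $2$. Their maximal development is causally geodesically complete and asymptotically simple. Both $\mathscr I^+$ and $\mathscr I^-$ are complete, and $\phi$ vanishes to infinite order on them.*

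**Remark.** Such data with $\phi\neq0$ exist. For example, take time-symmetric, spherically symmetric data with small compactly supported $\phi$; the constraints then reduce to a linear ODE for the mass function. The theorem assumes no symmetry. It makes no claim of smoothness at timelike infinity.

### 1.1. Limitations of the conformal field equations

For the metric $g$, the mass term becomes a potential $m^2\Omega^{-2}$, and negative powers of $\Omega$ enter the Bianchi equations too. Friedrich [Fri15] showed that the resulting system is regular only if $3m^2=2\lambda$, where $\lambda$ is the cosmological constant. This excludes (1.1).

One expects the singular terms to be harmless, since linear massive waves decay rapidly at null infinity. This goes back to Winicour [Win88] and Klainerman [Kla93] in flat space, and Sussman [Sus23] proved it on asymptotically Minkowski backgrounds. However, the decay costs derivatives. Heuristically, a wave of frequency $\nu$ in retarded time stays near the light cone until $r\sim\nu^2$, and there its frequency in the variable $1/r$ is $\nu^3$. This obstructs a direct iteration in the usual Sobolev spaces of the compactified manifold.

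### 1.2. The hyperboloidal problem

Let $\Sigma$ be a compact, connected, oriented $3$-manifold with nonempty boundary. By *smooth hyperboloidal data* we mean the Cauchy data induced on $\Sigma^\circ$ by $(\Omega_0^{-2}g_0,\phi)$, where $g_0,\Omega_0,\phi$ are smooth near $\Sigma=\{0\}\times\Sigma\subset\mathbb R\times\Sigma$ and

- $\Sigma$ is spacelike for $g_0$, $\Omega_0|_\Sigma$ is a boundary defining function, and $\Omega_0$ decreases along the future normal at $\partial\Sigma$;
- the equations (1.1) hold at the points of $\Sigma^\circ$;
- the Weyl tensor of $g_0$ vanishes on $\partial\Sigma$;
- $\phi$ and all its derivatives vanish on $\partial\Sigma$.

The first three conditions are those of the vacuum theory. The fourth is necessary if $\phi$ is to be smooth up to $\mathscr I$. Indeed, near a smooth null infinity, $\Box$ is $\Omega$ times an operator built from vector fields tangent to $\mathscr I$, so each use of $\phi=m^{-2}\Box\phi$ gains a power of $\Omega$.

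**Theorem 2.** *Any smooth hyperboloidal data have a development on $[0,T]\times\Sigma^\circ$, for some $T>0$, with smooth null infinity $\mathscr I=[0,T]\times\partial\Sigma$. The field $\phi$ is smooth up to $\mathscr I$ and vanishes there to infinite order.*

Now let $\Sigma=\{|y|\le1\}\subset\mathbb R^3$, and set
$$\bar z=e^{-\tau}(1,y)\in\mathbb R^{1,3},\qquad \bar\Omega=(1-|y|^2)e^{-2\tau},\qquad \bar g=\langle d\bar z,d\bar z\rangle .$$
Then $\bar\Omega^{-2}\bar g$ is the Minkowski metric in the coordinates $\bar z/\bar\Omega$, and $\Sigma^\circ$ is the hyperboloid $(t-\frac12)^2-r^2=\frac14$. Call data *$(\varepsilon,k)$-small* if, at the points of $\Sigma$, the derivatives of order $\le k$ of $g_0-\bar g$ and $\Omega_0-\bar\Omega$ are bounded by $\varepsilon$, and those of $\phi$ by $\varepsilon(1-|y|^2)^k$.

**Theorem 3.** *There are $k_0\in\mathbb N$ and $\varepsilon>0$ such that, for $(\varepsilon,k_0)$-small smooth hyperboloidal data, Theorem 2 holds on $[0,\infty)\times\Sigma$. The development is future causally geodesically complete, every null geodesic has a future endpoint on $\mathscr I$, and $\mathscr I$ is future complete.*

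### 1.3. Summary of methods

We foliate the spacetime by level sets of a proper time function $\rho$ and take $\Omega=\rho^{-2}$. In a suitable frame, the gravitational equations become transport equations coupled to the Bianchi system, with coefficients that are regular at a fixed null infinity. This reduction is modeled on Friedrich's conformal Gauss gauge [Fri95] and its version with matter [LV12]. Here the curves are physical geodesics, which become tangent to $\mathscr I$.

The estimates use only derivatives tangent to the level sets of $\rho$, namely geometric versions of the Lorentz generators. Hyperboloidal energies are due to Klainerman [Kla85], and intrinsic hyperboloids and boosts were used for (1.1) by Wang [Wan20]. For the curvature we use the Bel–Robinson tensor, as in [CK93].

The weights for the scalar field follow the exchange rate of [Kla93, Sus23]: one derivative pays for half a power of $1/r$. The singular terms in the gravitational equations are quadratic in $\phi$, and one of the two factors always has many derivatives to spare. That factor absorbs the singularity. Transversal derivatives are recovered only at the end, in the manner of characteristic boundary problems [Guè90].

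### Index of notation

- $V=\mathbb R^{1,3}$, with Minkowski product $\langle\cdot,\cdot\rangle$ and standard basis $\mathsf e_a$. We write $(u\wedge v)w=u\langle v,w\rangle-v\langle u,w\rangle$.
- Tensors are functions with values in tensor powers of $V$. The symbols $|\cdot|$ and $(\cdot,\cdot)$ denote the Euclidean norm and product of their components.
- $F*G$ is a constant linear combination of Lorentz invariant contractions of $F\otimes G$.
- $x,\Omega,\rho,z,\xi,N$ are prescribed functions, and $S=\partial_\tau$ (§2.1).
- $\omega,\beta,B,W,R,\Phi$ are the connection, curvature and matter variables (§2.1).
- $P$ and $D$ are covariant derivatives in the physical and conformal frames (§2.1). $M$ and $L$ are the Lorentz generators (§3.1).
- $b_k,w_k,\hat w_k,\psi_k,q_k$ are pointwise sizes (§3.2). $\mathbf A_n,\mathbf D_n,\mathbf G_n,\mathbf M_n$ are norms (§3.2, §4).

## 2. The proper-time compactification

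### 2.1. The gauge

Choose a boundary defining function $x\le1$ on $\Sigma$ as follows. In Theorem 2, $x$ is a strictly increasing function of a collar coordinate and equals $1$ outside the collar. In Theorem 3, $x=1-|y|^2$. Let $z_0:\Sigma\to V$ be smooth, nowhere zero and future directed, with $\langle z_0,z_0\rangle=-x$. On $[0,\infty)_\tau\times\Sigma_y$ put
$$\Omega=xe^{-2\tau},\quad \rho=\Omega^{-1/2},\quad z=e^{-\tau}z_0,\quad \xi=z/\Omega,\quad N=\xi/\rho .$$
Thus $\langle z,z\rangle=-\Omega$, $\langle N,N\rangle=-1$, $|z|\approx e^{-\tau}$, $\xi^0\approx e^\tau/x$ and $|N|\approx x^{-1/2}$. The map $\Lambda v=-v-2\Omega^{-1}\langle z,v\rangle z$ is a Lorentz transformation that fixes $z$ and reverses $z^\perp$.

Consider a solution of (1.1) and a spacelike hypersurface identified with $\Sigma^\circ$. Along it there is a unique future unit vector field whose dual $1$-form restricts to $-d\rho$. Choose an orthonormal frame $E_a$ in which this field has components $N$. Follow the geodesics it generates, transport the frame in parallel, and let $(\tau,y)$ label the point at proper time $\rho(\tau,y)-\rho(0,y)$ from $y$.

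Let $\theta$ be the dual coframe, $\omega$ the connection form, $D=d+\omega$, and $R=d\omega+\omega\wedge\omega$. Define
$$\beta=\theta-D\xi,\qquad \sigma=\Omega\Lambda\theta,\qquad \beta=B\sigma .$$
Then $\sigma$ is an orthonormal coframe for $g=\Omega^2\hat g$; let $e_a$ be its dual frame. We write $P_a=D_{E_a}$ and $D_a=D_{e_a}$, and treat $a$ as a tensor index. In schematic formulas $R$ stands for the tensor $R(e_a,e_b)$.

Let $W$ be the components in the frame $e_a$ of $\Omega^{-1}$ times the Weyl tensor of $g$, and put $\Phi=(\phi,P\phi)$. For a Weyl tensor $F$, write $Fz$ for its contraction with $z$, and $\operatorname{div}F=D^aF_{a\cdots}$.

**Proposition 2.1.** *We have $\omega(S)=0$, $\beta(S)=0$, $\langle z,\beta\rangle=0$, and*
$$\sigma=-Dz-\Omega\beta,\qquad \sigma(S)=z,\qquad 2\langle z,\sigma\rangle=d\Omega. \tag{2.1}$$
*The tensor $B$ is symmetric, $Bz=0$, and $P\xi=1+\Omega B$. The Levi-Civita connection of $g$ in the frame $e_a$ is $\omega+2z\wedge\beta$. Moreover,*
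$$R=\Omega W(\sigma,\sigma)+2\big(W(\sigma,\sigma)z\big)\wedge z+R^{\rm m},\qquad R\xi=-W(\sigma,\sigma)z+R^{\rm m}\xi, \tag{2.2}$$
$$S\omega=R(S,\cdot),\qquad S\beta=-R(S,\cdot)\xi,\qquad \operatorname{div}W=z*B*W+J. \tag{2.3}$$
*Here $R^{\rm m}=\Omega^{-4}z^{*4}*\Phi*\Phi$ and $J=\Omega^{-7}z^{*6}*Y$, where $Y=\Phi*P\Phi$ is the Cotton tensor of $\hat g$.*

*Proof.* By construction $\omega(S)=0$ and $\theta(S)=\xi=S\xi$. The Gauss lemma gives $\langle\xi,\theta\rangle=-\rho\,d\rho=\langle\xi,D\xi\rangle$, so $\langle z,\beta\rangle=0$. From $\langle z,Dz\rangle=-d\Omega/2$ we get $\Omega\Lambda D\xi=-Dz$, and (2.1) follows. Since $Bz=0$, we have $\beta=-\Omega B\theta$, so $P\xi=1+\Omega B$. This is the Hessian of $-\rho^2/2$, so it is symmetric.

The condition $D\theta=0$ reads $D\beta=-R\xi$. Contracting this and the definition of $R$ with $S$ gives the transport equations. It also gives $D\sigma=-d\Omega\wedge\beta$. By the symmetry of $B$, $(2z\wedge\beta)\wedge\sigma=d\Omega\wedge\beta$, so $\omega+2z\wedge\beta$ is torsion free for $\sigma$.

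The Weyl part of $R$ is $\Omega\Lambda W(\sigma,\sigma)\Lambda$. For antisymmetric $A$ one has $\Omega\Lambda A\Lambda=\Omega A+2(Az)\wedge z$, which gives (2.2). The remainder $R^{\rm m}$ is built from the Schouten tensor
$$\tfrac12d\phi\otimes d\phi+\tfrac1{12}(m^2\phi^2-|d\phi|_{\hat g}^2)\hat g,$$
and $\theta(e_a)=\Omega^{-1}\Lambda\mathsf e_a=\Omega^{-2}z*z$. Finally, the Weyl tensor $C$ satisfies $\nabla_a(\Omega^{-1}C^a{}_{bcd})=\Omega^{-1}\hat\nabla_aC^a{}_{bcd}=\Omega^{-1}Y_{bcd}$. In the frame $e_a$ this is the last equation of (2.3). ∎

From (2.1)–(2.3) we obtain
$$S(e^\tau\sigma)=\Omega B\,e^\tau\sigma,\qquad SB=B-\Omega B^2+W(z,\cdot)z+\Omega^{-1}z*z*R^{\rm m}. \tag{2.4}$$
Differentiating the Klein–Gordon equation gives $(\Box-m^2)\Phi=\Phi*\Phi*\Phi$.

### 2.2. The reduced system

We recall the algebra of the Bianchi equations [CK93, Ch. 7]. The evolution equations for the electric and magnetic parts of a Weyl tensor $F$ have the form $\pi(\operatorname{div}F)=Q^aD_aF$. Here $\pi$ is a constant linear map, the $Q^a$ are constant symmetric matrices, and $Q^0=1$. The Bel–Robinson vector $(F,Q^aF)$ is future causal.

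For future causal $v$, the matrix $Q(v)=-v_aQ^a$ has eigenvalues $v^0+j|\vec v|/2$, with $j=0,\pm1,\pm2$. If $\vec v\ne0$ and $\ell=(1,\vec v/|\vec v|)$, the projection $\Pi$ onto the lowest eigenspace has range $\{F:F\ell=0\}$, and $\Pi Q^a\Pi=\ell^a\Pi$. Consequently
$$(F,Q(z)F)\approx e^\tau|\hat F|^2,\qquad\text{where }\hat F=(Fz,\ \Omega^{1/2}F). \tag{2.5}$$

The *reduced system* has unknowns $(\omega,\beta,W,\Phi,U)$, where $U$ replaces $P\Phi$, and $\sigma$ and $R$ are defined by (2.1) and (2.2). It consists of the transport equations in (2.3), the image under $\pi$ of the last equation there, and
$$P_0\Phi=U_0,\qquad P_0U_0-\textstyle\sum_iP_iU_i=-m^2\Phi+\Phi*\Phi*\Phi,\qquad P_0U_i-P_iU_0=R(E_0,E_i)\Phi .$$
It is symmetric hyperbolic where $x>0$, provided that for some $C_0$
$$|e^\tau\sigma|+|e^{-\tau}\sigma^{-1}|+|\omega|\le C_0,\qquad e^{-2\tau}g(d\tau,d\tau)\le-1/C_0. \tag{2.6}$$
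Forms are measured using $\partial_\tau$ and a fixed smooth frame on $\Sigma$. The constraint $\langle z,\beta\rangle=0$ is preserved by the transport equation, so $g(d\Omega,d\Omega)=-4\Omega$. Hence the level sets $H_\rho$ of $\rho$ are spacelike. In the equations for $(\omega,\beta,W)$, only $R^{\rm m}$ and $J$ contain negative powers of $\Omega$.

### 2.3. Initial data and local solvability

**Proposition 2.2.** *Given smooth hyperboloidal data, the frame can be chosen so that $z_0$, the initial values of $(\omega,\beta,W)$, and all their $\tau$-derivatives are smooth on $\Sigma$. Condition (2.6) holds at $\tau=0$, and all derivatives of $(\Phi,U)$ vanish on $\partial\Sigma$. For $(\varepsilon,k)$-small data, $z_0-(1,y)$, $\omega$, $\beta$ and $W$ are $O(\varepsilon)$ in $C^{k-4}(\Sigma)$.*

*Proof.* For any smooth $f$, put $\Omega=e^f\Omega_0$ and $g=e^{2f}g_0$. On $\Sigma$ we then have
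$$\operatorname{Ric}(\hat g)=\operatorname{Ric}(g)+2\Omega^{-1}\nabla\nabla\Omega+\big(\Omega^{-1}\Box_g\Omega-3\Omega^{-2}g(d\Omega,d\Omega)\big)g, \tag{2.7}$$
and the left side vanishes to infinite order at $\partial\Sigma$. In particular $d\Omega_0$ is null there.

Take $f|_\Sigma=\log(x/\Omega_0)$. Let $\nu$ be the future unit normal for $g_0$. The condition $g(d\Omega,d\Omega)=-4\Omega$ on $\Sigma$, with $\nabla\Omega$ future directed, reads
$$\nu\Omega_0+\Omega_0\,\nu f=-\big(4x+e^{-2f}|dx|^2_{g_0|_\Sigma}\big)^{1/2}.$$
Since $d\Omega_0$ is null at $\partial\Sigma$, this determines a smooth $\nu f$. Then $\Omega$ has the same $1$-jet along $\Sigma^\circ$ as $\rho^{-2}$. Choose a smooth $g$-orthonormal frame $e_a$ along $\Sigma$, and let $z_0$ be the components of $\nabla\Omega/2$.

Multiplying (2.7) by $\Omega$ gives $2\nabla\nabla\Omega+(\Box_g\Omega+12)g=O(x)$. Taking the trace, we find $\nabla\nabla\Omega=-2g+O(x)$. By Proposition 2.1, on $T\Sigma$,
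$$\beta=\Omega^{-1}(\nabla z+\sigma),\qquad \omega=\Gamma-2z\wedge\beta,$$
where $\Gamma$ is the connection form of $g$. Both are therefore smooth, and $W$ is smooth by hypothesis. The fields $\Phi,U$ vanish to infinite order at $\partial\Sigma$. The $\tau$-derivatives are computed from the reduced system, in which every singular term has a factor $\Phi$ or $U$.

For small data, choose the coframe close to $-d\bar z$. The model has $\omega=\beta=W=0$, and division by $x$ costs one derivative. ∎

Let $\mathcal M_{T,\rho_1}=\{0\le\tau\le T,\ \rho\le\rho_1\}$, where $\rho_1$ is large compared with $e^T$. This is a compact subset of $\{x>0\}$.

**Proposition 2.3.** *The reduced system with these data has a unique smooth solution on $\mathcal M_{T,\rho_1}$ for small $T$. It can be continued as long as it is bounded in $C^1$ and satisfies (2.6). It arises from a solution of (1.1) as in §2.1.*

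*Proof.* The boundary $\{\rho=\rho_1\}$ is spacelike, and $S$ points outward there. So the first two claims are the local existence theorem and continuation criterion for quasilinear symmetric hyperbolic systems [Kat75, Rin09].

Call a point *good* if the last claim holds near it. The time function $(T-\tau)^{-1}+(\rho_1-\rho)^{-1}$ has compact sublevel sets. If some point of its domain is not good, choose such a point $p$ at which it is minimal. Let $\Sigma'$ be the level set through $p$, or $\Sigma'=\Sigma$ if $\tau(p)=0$. By continuity or by hypothesis, the data induced on $\Sigma'$ near $p$ satisfy the constraints, and the unknowns have their geometric values there.

Solve (1.1) locally with these data [Rin09], and apply the construction of §2.1 starting from the given frame on $\Sigma'$. This yields a solution of the reduced system. By the Gauss–Codazzi equations it has the same values on $\Sigma'$. By uniqueness, $p$ is good, a contradiction. ∎

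In §§3–4 we work with a solution on $\mathcal M_{T,\rho_1}$ that satisfies (2.6). No constant depends on $T$ or $\rho_1$.

## 3. Boosts and commutators

### 3.1. The Lorentz generators

For $\lambda\in\mathfrak{so}(V)$, let $K_\lambda$ be the vector field with $\theta(K_\lambda)=\lambda\xi$, or equivalently $\sigma(K_\lambda)=-\lambda z$. It is tangent to $H_\rho$. Put
$$M_\lambda F=D_{K_\lambda}F,\qquad L_\lambda F=M_\lambda F-\lambda\cdot F,$$
where $\lambda\cdot$ is the action on tensors. We regard $\lambda$ as a further tensor index. Then $M$ has components $\xi_aP_b-\xi_bP_a=-(z_aD_b-z_bD_a)$, and $M-L$ is a constant linear map. The operator $L$ obeys the Leibniz rule for $*$ and annihilates $\Omega$.

Let $P^\perp$ be the part of $P$ orthogonal to $N$. Directly from the definitions,
$$L_\lambda z=\Omega B\lambda z,\quad P^\perp=z*M,\quad \Omega D_a=(z*M)_a-z_aS,\quad E_a=-\Omega e_a-2z_aS. \tag{3.1}$$
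If $v\perp z$, then $v\cdot P=M_\lambda$ with $\lambda=-v\wedge\mathsf e_0/\xi^0$. Hence
$$|v\cdot PF|\lesssim xe^{-\tau}|v|\,|MF|. \tag{3.2}$$

For an orthonormal basis $f_i$ of $N^\perp$, set $|PF|_N^2=|N\cdot PF|^2+\sum_i|f_i\cdot PF|^2$. Subtracting from $f_i$ the multiple of $N$ with the same time component shows that
$$f_i=O(1)N+O(1). \tag{3.3}$$
Also $x^{1/2}|PF|\lesssim|PF|_N\lesssim x^{-1/2}|PF|$.

**Lemma 3.1.** *For any tensor $F$:*

(a) *$P_aL_\lambda F-(L_\lambda PF)_a=\Omega(\lambda B\mathsf e_a)\cdot PF+R(E_a,K_\lambda)F$, and the last term has the form $z^{*3}*R*F$.*

(b) *$[D,L]F=z*B*MF+z*B*SF+z*R*F$, and $[S,L]F=z*z*(B*MF+R*F)$.*

(c) *If $v\perp z$, then $L_\lambda(v\cdot PF)=v\cdot PL_\lambda F+v'\cdot PF+z^{*3}*v*R*F$, where $v'=L_\lambda v-\Omega\lambda Bv$ is again orthogonal to $z$.*

(d) *$[\Box,L]F$ is a sum of contractions of $\Omega\,v\cdot P(PF)$, with $v=B\mathsf e_c\perp z$, and of*
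$$\Omega z*(LB+B+R)*PF+\Omega z*z*R*(SF+F)+\xi*(\Phi*P\Phi*F+\Phi*\Phi*PF).$$

(e) *If $F$ has the Weyl symmetries in four of its indices, then $SF=1*MF+z*\operatorname{div}F$.*

*Proof.* For (a), differentiate $M_\lambda F=(\lambda\xi)\cdot PF$ using $P\xi=1+\Omega B$. The contribution of $1$ cancels the action of $\lambda$ on the index $a$.

For (b), do the same with $M_\lambda F=-(\lambda z)\cdot DF$ and $Dz=-(1+\Omega B)\sigma$. The torsion $D\sigma=-d\Omega\wedge\beta$ contributes terms $z_aB_b^cD_c=B_b^c(z_aD_c-z_cD_a)$ to $[D_a,D_b]$, and (3.1) handles $\Omega D$. By (2.4), $[S,K_\lambda]=\Omega(B\lambda z)^ae_a$ with $B\lambda z\perp z$. This gives the second formula.

The formula in (c) follows from (a). Moreover $\langle v',z\rangle=-\langle v,\Omega B\lambda z\rangle+\Omega\langle Bv,\lambda z\rangle=0$.

For (d), note that $\lambda\cdot$ commutes with $\Box$, and
$$[\Box,M_\lambda]F=(\lambda\Box\xi)\cdot PF+2\big(\lambda(1+\Omega B)\mathsf e^c\big)^aP_cP_aF+(\lambda\xi)^a[\Box,P_a]F .$$
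Since $BN=0$ and $N\cdot PN=0$, the divergence $\Box\xi=P^c(\Omega B\mathsf e_c)$ involves only $P^\perp$. So it equals $\Omega z*MB$. In the second term, $\Omega B$ gives the terms with $v$, and $1$ gives $R(E,E)F=\Omega z*z*R*F$, by (3.1). The third term consists of $R(K_\lambda,E_c)P^cF$, and of terms containing the Ricci tensor or its derivative. By (3.1) and $z\cdot P=\Omega S$, the former equals $\Omega(z*R*PF+z*z*R*SF)$.

For (e), in four dimensions $D_{[a}F_{bc]de}$ is a linear expression in $\operatorname{div}F$. Contract it with $z^a$, and use $z^aD_bF_{ac}=(z^aD_b-z_bD^a)F_{ac}+z_bD^aF_{ac}$. ∎

The Cotton tensor has a cancellation that gives decay in time:
$$Y=z*M\Phi*\big(P\Phi+\Omega^{-2}z^{*4}*\Phi\big). \tag{3.4}$$
To see this, let $v=P\phi$, $H=Pv$ and $u=(\operatorname{tr}H)v-Hv$. Using $m^2\phi=\operatorname{tr}H$,
$$Y_{bcd}=\tfrac12(v_dH_{cb}-v_cH_{db})+\tfrac16(u_c\eta_{db}-u_d\eta_{cb}).$$
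This bilinear expression vanishes if $v\parallel N$ and $H\parallel N\otimes N$. The remaining parts of $v$ and $H$ are built from $P^\perp\Phi=z*M\Phi$ and $N\otimes N=\Omega^{-1}z\otimes z$, which proves (3.4).

### 3.2. The commuted equations

Define
$$b_k=e^{-2\tau}\sum_{i\le k}|L^iB|,\qquad w_k=e^{-4\tau}\sum_{i\le k}|L^iW|,\qquad \hat w_k=e^{-3\tau}\sum_{i\le k}|\widehat{L^iW}|,$$
$$\psi_k=\rho^{3/2}\sum_{i\le k}\big(|L^i\Phi|+|PL^i\Phi|_N\big),\qquad q_k=b_k+\hat w_k+e^{-\tau}x\psi_k .$$
Note that $x^{1/2}w_k\lesssim\hat w_k\lesssim w_k$.

Parametrize $H_\rho$ by $y$ and give it the measure $d\mu=dy/x$. Let $\|\cdot\|_{p,r}$ be the norm of $L^p(d\log\rho;L^r(H_\rho,\mu))$ on $\mathcal M_{T,\rho_1}$. Fix $n\ge100$, put $l=\lfloor n/2\rfloor+1$, and set
$$\mathbf A=\mathbf A_n=\sup(b_l+\hat w_l)+\|x^{1/2}w_l\|_{2,\infty}+\sum_{j\le l}\sup\big(x^{4-(n-j)/2}\psi_j\big).$$
Constants in $\lesssim$ may depend on $n,m,C_0,\Sigma,x$ and on bounds for $z_0$. Those in $\lesssim_*$, and those written $C_*$, may also depend on an upper bound for $\mathbf A$.

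**Proposition 3.2.** *For $k\le n$,*
$$e^{-2\tau}|L^kR|\lesssim_*q_k, \tag{3.5}$$
$$e^{-2\tau}|(S-1)L^kB|\lesssim\hat w_k+C_*\mathbf Aq_k, \tag{3.6}$$
$$e^{-5\tau}|\operatorname{div}L^kW|\lesssim_*\mathbf A(w_k+q_k+x\psi_k)+w_lq_k, \tag{3.7}$$
$$\rho^{5/2}|(\Box-m^2)L^k\Phi|\lesssim_*x^{1/2}q_0\psi_k+\sum_{i+j\le k,\ j<k}q_i\psi_j. \tag{3.8}$$
*If $k<n$, the term $x\psi_k$ in (3.7) may be replaced by $e^{-\tau}x\psi_{k+1}$.*

*Proof.* Let $\mathcal G^s_i$ denote any sum of $*$-products of $a\geq 0$ factors $z$ and $r\ge1$ factors $L^jB$ or $L^jR$, with $2r-a=s$ and at most $i$ derivatives in total. By (3.1), $L\mathcal G_i^s=\mathcal G^s_{i+1}$, and $L^iz=\Omega\mathcal G^1_{i-1}$ for $i\ge1$.

In a product with at most $n$ derivatives in total, all factors but one have at most $l$. For these we use
$$q_l\lesssim\mathbf A,\qquad \psi_l\lesssim\mathbf Ax^{20}. \tag{3.9}$$
In particular, (3.5) up to order $i$ implies $|\mathcal G_i^s|\lesssim_*e^{s\tau}q_i$.

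*Proof of (3.5).* We induct on $k$ and differentiate (2.2). In the Weyl part, each $L^jW$ is contracted with $z$ or multiplied by $\Omega$, because a differentiated $z$ carries a factor $\Omega$. So this part is controlled by $\hat w_k$ and by products $q_i\hat w_j$ with $i+j<k$. The terms of $e^{-2\tau}L^kR^{\rm m}$ have size $e^{-\tau}x^{-5/2}\psi_i\psi_j$, possibly times lower order factors $q$. By (3.9) they are $\lesssim_*\mathbf Aq_k$.

*Proof of (3.6).* Differentiate (2.4) and use Lemma 3.1(b). The only term that is linear in the fields is $(L^kW)(z,\cdot)z$. The matter term has size $e^{-\tau}x^{-7/2}\psi_i\psi_j$. The other terms are estimated as above.

*Proof of (3.7).* By Lemma 3.1(b) and (e), for $F=L^jW$,
$$\operatorname{div}LF=L\operatorname{div}F+z*B*(LF+F+z*\operatorname{div}F)+z*R*F .$$
Induction from (2.3) gives
$$\operatorname{div}L^kW=\sum_{i+j\le k}\mathcal G^1_i*L^jW+L^kJ+\sum_{i+j<k}\mathcal G_i^0*L^jJ .$$
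After scaling, the first sum is bounded by terms $q_iw_j$. These are $\lesssim\mathbf Aw_k$ if $i\le l$, and $\le q_kw_l$ otherwise.

For the other terms, Lemma 3.1(a) gives
$$\rho^{3/2}|L^rPL^j\Phi|\lesssim_*x^{-1/2}\Big(\psi_{r+j}+\sum_{i+j'<r+j}q_i\psi_{j'}\Big). \tag{3.10}$$
Thus the terms of $e^{-5\tau}L^kJ$ have size $x^{-6}\psi_i\psi_j$ with $i+j\le k$, possibly times factors $q$. If we use (3.4) instead, the size is $e^{-\tau}x^{-8}\psi_i\psi_j$ with $i+j\le k+1$. Now apply (3.9).

*Proof of (3.8).* Write
$$(\Box-m^2)L^k\Phi=L^k(\Phi*\Phi*\Phi)+\sum_{j<k}L^{k-1-j}[\Box,L]L^j\Phi,$$
and consider the terms of Lemma 3.1(d).

- By Lemma 3.1(c), the terms with $v$ produce terms $\Omega\,v^{(i)}\cdot P(L^rPL^j\Phi)$, where $v^{(i)}=\mathcal G^2_i$ is orthogonal to $z$ and $i+r+j<k$. By (3.2) and (3.10), their contribution has size $xq_i\psi_{r+j+1}$, plus terms in the sum in (3.8). The index $r+j+1$ equals $k$ only if $i=0$. The curvature terms in Lemma 3.1(c) are of the next type.
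- Terms $\Omega\mathcal G^1_i*PL^{j}\Phi$, with $j<k$ and $i+j\le k$, contribute $\rho\cdot xe^{-\tau}q_i\cdot x^{-1/2}\psi_j=q_i\psi_j$.
- Terms $\Omega\mathcal G_i^0*(S+1)L^j\Phi$, in the same range, contribute at most $q_i\psi_j$. This is because $S=\rho N\cdot P$ and $\rho^2\Omega=1$.
- Cubic terms have size at most $e^{-\tau}x^{-1/2}\psi_{j_1}\psi_{j_2}\psi_{j_3}$ with $j_1\le j_2\le j_3$, possibly times factors $q$. If one of those factors has order $i>l$, the product is $\lesssim_*q_i\psi_{j_3}$. Otherwise it is $\lesssim_*xq_{j_2}\psi_{j_3}$, by (3.9). ∎

## 4. Propagation along null infinity

Fix $\delta=1/10$. For $\gamma\in\mathbb R$, put $\chi_k=e^{-\gamma\tau}x^{(\delta-1-n+k)/2}$ and
$$\mathbf G_k(\gamma)=\|e^{-\gamma\tau}(b_k+\hat w_k)\|_{\infty,2}+\|e^{-\gamma\tau}x^{1/2}(b_k+w_k)\|_{2,2},$$
$$\mathbf M_n(\gamma)=\sum_{k\le n}\big(\|\chi_k\psi_k\|_{\infty,2}+\|\chi_k\psi_k\|_{2,2}\big).$$
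Each derivative below top order gains a factor $x^{1/2}$.

Let $\mathbf D_n$ be the supremum over $\{\tau=0\}$ and $k\le n$ of
$$|\partial_y^{\le1}L^k(B,W)|+x^{-n}|\partial_y^{\le1}(L^k\Phi,PL^k\Phi)| .$$
By Proposition 2.2, $\mathbf D_n$ is finite for every $n$. For $(\varepsilon,k_0)$-small data with $k_0$ large, $\mathbf D_{100}\lesssim\varepsilon$.

### 4.1. Pointwise bounds

**Lemma 4.1.** *For $j\le k-2$ and $k\le n$,*
$$b_j+\hat w_j\le Ce^{\gamma\tau}(\mathbf G_k(\gamma)+\mathbf D_n),\qquad \psi_j\le Ce^{\gamma\tau}x^{(n-j)/2-2}(\mathbf M_n(\gamma)+\mathbf D_n),$$
$$\|x^{1/2}w_j\|_{2,\infty}\lesssim\|x^{1/2}w_{j+2}\|_{2,2}+\mathbf D_n .$$
*The constant $C$ depends on $\gamma$ and on an upper bound for $e^{-2\tau}(|B|+|R|)$. Such an upper bound is in turn controlled by $\gamma$, $T$ and $\mathbf G_n(\gamma)+\mathbf M_n(\gamma)+\mathbf D_n$.*

*Proof.* Give $\Sigma^\circ$ a metric with cylindrical end $dx^2/x^2+d\vartheta^2$. By our choice of $x$, the sets $\{e^{-2}c\le x\le c\}$, $0<c\le1$, have bounded $\mu$-measure and satisfy a uniform cone condition. For a point $p$, the set with $c=x(p)$ parametrizes the cell $H_{\rho(p)}\cap\{\tau(p)-1\le\tau\le\tau(p)\}$.

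A unit vector $X$ on $\Sigma^\circ$ lifts to the vector $\tilde X=X+(Xx/2x)S$, which is tangent to $H_\rho$. By (2.6), $\tilde X=K_\lambda$ for $\lambda=\sigma(\tilde X)\wedge\mathsf e_0/z^0=O(1)$. So $|\tilde XF|\lesssim|LF|+|F|$.

Suppose that $f_0,f_1,f_2\ge0$ satisfy $f_i+|\tilde Xf_i|\lesssim f_{i+1}$ for $i=0,1$. Extend $f_0,f_1$ to $\tau<0$ by their values at $\tau=0$. The embeddings $W^{1,6}\subset L^\infty$ and $H^1\subset L^6$ on the cell give
$$f_0(p)\lesssim\|f_2\|_{L^2(\text{cell}\,\cap\{\tau\ge0\})}+1_{\tau(p)\le1}\cdot(\text{initial values of }f_i,\ Xf_i\text{ on the cell},\ i\le1).$$
We apply this in the following order:

1. to $b_j$ and $w_j$, and to $\rho^{3/2}\sum_{i\le j}|L^i\Phi|$;
2. to $\hat w_j$, where the constant depends on $\sup b_0$ through $Lz$;
3. to $\rho^{3/2}\sum_{i\le j}(|L^i\Phi|+|PL^i\Phi|)$, where by Lemma 3.1(a) it depends on $\sup e^{-2\tau}(|B|+|R|)$.

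The last supremum is bounded by the first two steps and (2.2). Passing between $|\cdot|$ and $|\cdot|_N$ in the third step costs a factor $x^{-1}$. In the bound for $w_j$, the initial term is square integrable in $\log\rho$ because $x^{1/2}\lesssim\rho^{-1}$ for $\tau\le1$. ∎

### 4.2. The gravitational field

**Lemma 4.2.** *Let $\gamma\ge-1/2$. Assume that $\sup(|\omega|+b_0)$ is small, or that $\gamma$ is large in terms of it. Then, for $k\le n$,*
$$\mathbf G_k(\gamma)\lesssim\mathbf D_n+\frac{C_*\mathbf A}{(1+\gamma)^{1/2}}\Big(\mathbf G_k(\gamma)+\sum_{p=2,\infty}\|e^{-\gamma\tau}x\psi_k\|_{p,2}\Big).$$
*If $k<n$, then $x\psi_k$ may be replaced by $e^{-\tau}x\psi_{k+1}$.*

*Proof.* For $F=L^iW$ with $i\le k$, let $\mathbf j=(F,Q^aF)e_a$. By Proposition 2.1 and (2.6),
$$\operatorname{div}_g\mathbf j=2(F,\pi\operatorname{div}F)+O\big(e^\tau(|\omega|+b_0)|F|^2\big),\qquad \mathbf j\tau\approx e^\tau|F|^2 .$$
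Also $\mathbf j\log\rho=\Omega^{-1}(F,Q(z)F)$ and $d\mathrm{vol}_g\approx e^{-4\tau}x\,d\log\rho\,d\mu$.

Integrate the divergence of $e^{-(5+2\gamma)\tau}\mathbf j$ over $\mathcal M_{T,\rho'}$, for each $\rho'\le\rho_1$. The flux through $\{\tau=T\}$ is nonnegative, and the derivative of the weight absorbs the error term. By (2.5) and Cauchy–Schwarz,
$$\|e^{-\gamma\tau}\hat w_k\|_{\infty,2}+\|e^{-\gamma\tau}x^{1/2}w_k\|_{2,2}\lesssim\mathbf D_n+(1+\gamma)^{-1/2}\sum_{i\le k}\|e^{-(\gamma+5)\tau}x^{1/2}\operatorname{div}L^iW\|_{2,2}.$$
Insert (3.7). For its last term, use
$$\|e^{-\gamma\tau}x^{1/2}w_lq_k\|_{2,2}\le\|x^{1/2}w_l\|_{2,\infty}\|e^{-\gamma\tau}q_k\|_{\infty,2}.$$
This proves the claim for $W$.

Next, $f=e^{-2\tau}L^iB$ satisfies $(S+1)f=e^{-2\tau}(S-1)L^iB$. The flow of $S$ permutes the $H_\rho$ and preserves $x$ and $\mu$. By Duhamel's formula and Minkowski's inequality, in each of the two norms defining $\mathbf G_k$, the norm of $f$ is at most $C\mathbf D_n$ plus $(1+\gamma)^{-1}$ times the norm of the source. Apply (3.6) and the bound for $W$ just proved. ∎

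### 4.3. The massive field

**Lemma 4.3.** *For $\gamma\ge\delta$,*
$$\mathbf M_n(\gamma)\lesssim\mathbf D_n+\frac{C_*(\mathbf A+\sup|\omega|)}{(1+\gamma)^{1/2}}\big(\mathbf G_n(\gamma)+\mathbf M_n(\gamma)\big).$$

*Proof.* Write $\hat g=-d\rho^2+\rho^2h$. The second fundamental form of $H_\rho$ is $\rho^{-1}(1+\Omega B)$ on $N^\perp$. Let $F=L^k\Phi$ and $\Psi=\rho^{3/2}F$, and let primes denote $N\cdot P=\rho^{-1}S$. With $\Delta_h$ the connection Laplacian of $D$ on $(H_\rho,h)$,
$$\Psi''+m^2\Psi-\rho^{-2}\Delta_h\Psi=\tfrac34\rho^{-2}\Psi-\rho^{-1}\Omega(\operatorname{tr}B)\big(\Psi'-\tfrac32\rho^{-1}\Psi\big)-\rho^{3/2}(\Box-m^2)F. \tag{4.1}$$

We need a few facts about $h$. If $X$ is a unit vector for $h$, then (3.3) gives $\sigma(X)=cz+O(\rho^{-1})$ for some scalar $c$. Since $B$, $\omega$ and $R(S,\cdot)$ vanish in the direction of $S$,
$$|Sh|_h\lesssim xb_0,\qquad |\omega(X)|\lesssim x^{1/2}|\omega|,\qquad |R(S,X)|\lesssim_*x^{1/2}q_0. \tag{4.2}$$
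From (2.6) and $g=\Omega^2\hat g$ we get $d\mathrm{vol}_h\approx x^{-1}d\mu$ and $1-|d\tau|_h^2\approx x$. From (3.2) we get $|D\Psi|_h\lesssim|L\Psi|+|\Psi|$.

Define
$$\mathcal E_k=|\Psi'|^2+m^2|\Psi|^2+\rho^{-2}|D\Psi|_h^2,\qquad \mathbf j=\mathcal E_kS-2\rho^{-1}(\Psi',D\Psi)^\sharp .$$
Then $\psi_k\approx\sum_{i\le k}\mathcal E_i^{1/2}$. The part of $\mathbf j$ tangent to $H_\rho$ has $h$-length at most $\mathcal E_k$. Therefore
$$\mathbf j\log\rho=\mathcal E_k,\qquad \mathbf j\tau\gtrsim x\mathcal E_k,\qquad |\mathbf j\log x|\lesssim\rho^{-1}\big(\mathcal E_k+\mathcal E_k^{1/2}\mathcal E_{k+1}^{1/2}\big).$$

Pair (4.1) with $2\rho\Psi'$, and compute the divergence of $\mathbf j$ for the measure $d\log\rho\,d\mathrm{vol}_h$. Differentiating $\rho^{-2}$ gives the favorable term $-2\rho^{-2}|D\Psi|_h^2$. The variation of $h$, the failure of $D$ to preserve $(\cdot,\cdot)$, and the commutator of $S$ with $D$ are controlled by the three bounds in (4.2). Hence
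$$\operatorname{div}\mathbf j\lesssim\rho^{-1}\mathcal E_k+\mathcal E_k^{1/2}Z_k,\qquad Z_k=\rho^{5/2}|(\Box-m^2)F|+C_*x^{1/2}(|\omega|+q_0)\psi_k .$$

Multiply $\mathbf j$ by
$$\varpi=e^{C'/\rho}\rho^{-2\delta}e^{-2(\gamma-\delta)\tau}x^{k-n},\qquad\text{so that}\quad \varpi\,d\mathrm{vol}_h\approx\chi_k^2\,d\mu .$$
For $C'$ large, the first factor absorbs all terms $\rho^{-1}\mathcal E_k$. The next two factors give a good bulk term $\gtrsim(1+\gamma x)\mathcal E_k$. The last factor gives the error $(n-k)\rho^{-1}\mathcal E_k^{1/2}\mathcal E_{k+1}^{1/2}$.

Now $\rho^{-1}\chi_k\le\chi_{k+1}$ and $1+\gamma x\ge(1+\gamma)x$. Integrating, we obtain
$$\sum_{p=2,\infty}\|\chi_k\mathcal E_k^{1/2}\|_{p,2}\lesssim\mathbf D_n+(n-k)\|\chi_{k+1}\mathcal E_{k+1}^{1/2}\|_{2,2}+(1+\gamma)^{-1/2}\|\chi_kx^{-1/2}Z_k\|_{2,2}.$$
Downward induction from $k=n$ removes the middle term.

It remains to insert (3.8). The terms with a factor $x^{1/2}\psi_k$ are bounded by $(\mathbf A+\sup|\omega|)\mathbf M_n$. For the terms $q_i\psi_j$ with $j<k$, there are two cases.

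- If $i\le l$, then $\chi_kx^{-1/2}q_i\psi_j\lesssim\mathbf A\chi_j\psi_j$.
- If $i>l$, then $j\le l$ and $k-j>l$. By the definition of $\mathbf A$,
$$\chi_kx^{-1/2}q_i\psi_j\le\mathbf Ae^{-\gamma\tau}x^{(k-j)/2-5}q_n\le\mathbf Ae^{-\gamma\tau}x^{1/2}q_n .$$

Both are controlled in $\|\cdot\|_{2,2}$ by $\mathbf A(\mathbf G_n+\mathbf M_n)$. ∎

**Proposition 4.4.** (a) *If $\gamma$ is large in terms of a bound for $\mathbf A_n$, then $\mathbf G_n(\gamma)+\mathbf M_n(\gamma)\lesssim\mathbf D_n$. The implied constant is independent of $\gamma$ and of that bound.*

(b) *If $\mathbf A_n+\sup|\omega|$ is small enough, then $\mathbf G_n(\delta)+\mathbf M_n(\delta)+\mathbf G_{n-1}(-1/2)\lesssim\mathbf D_n$.*

*Proof.* All norms are finite on $\mathcal M_{T,\rho_1}$. Add Lemmas 4.2 and 4.3 and absorb the last terms. For $\mathbf G_{n-1}(-1/2)$, use the second form of Lemma 4.2. Its matter term $e^{-\tau/2}x\psi_n$ is controlled by $\mathbf M_n(\delta)$. ∎

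## 5. From tangential regularity to smoothness

**Proposition 5.1.** *Suppose that the solution exists on $[0,T]\times\Sigma^\circ$, with $T<\infty$, and satisfies (2.6) and $\mathbf A_{100}<\infty$ there. Then $\omega,\beta,W$ extend smoothly to $[0,T]\times\Sigma$, and $\Phi$ vanishes to infinite order at $x=0$.*

*Proof.* *Step 1: boost regularity.* If $\mathbf A_n<\infty$, Proposition 4.4(a) bounds $\mathbf G_n+\mathbf M_n$ uniformly in $\rho_1$. Lemma 4.1 then gives $\mathbf A_{n+1}<\infty$. So, for every $k$, the quantities $b_k,\hat w_k$ are bounded and $\psi_k=O(x^\infty)$.

*Step 2: tangential regularity in coordinates.* Near the boundary use coordinates $(\tau,\Omega,\vartheta)$. Let the fields $\mathcal T_\alpha$ consist of $\mathcal T_0=\partial_\tau|_\Omega$ and a spanning family on $\partial\Sigma$. They commute with $\partial_\Omega$ and with $S=\mathcal T_0-2\Omega\partial_\Omega$. As in Lemma 4.1, each $\mathcal T_\alpha$ equals $K_\lambda$, with $\lambda$ a smooth linear function of $\sigma$.

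Suppose that $\sigma,\omega$ have $r-1$ bounded $\mathcal T$-derivatives. By Step 1, $B$, $R$ and $\hat W$ then have $r$. Applying Gronwall's inequality to the differentiated transport equations (2.3) and (2.4), so do $\sigma,\omega$. Hence all $\mathcal T$-derivatives of $\omega,\beta,\hat W$ are bounded, and those of $\Phi,U$ are $O(x^\infty)$.

*Step 3: the matter terms.* Since $H_\rho$ is spacelike, the reduced system can be solved for the $\partial_\Omega$-derivatives. The resulting coefficients grow at most like a power of $1/x$. By induction, every derivative of every unknown has at most such growth. The equations for $(\Phi,U)$ are linear in $(\Phi,U)$ with coefficients of this kind, so all derivatives of $(\Phi,U)$ are $O(x^\infty)$. The same then holds for $R^{\rm m}$, $R^{\rm m}\xi$ and $J$. We call such terms *flat*.

*Step 4: transversal derivatives.* Let $\Pi$ and $\ell$ be associated with $z$ as in §2.2. Put $W'=(1-\Pi)W$ and $W''=\Pi W$. Near $x=0$, $W'$ is a linear function of $(Wz,\Omega W)$ with smooth coefficients. So all its $\mathcal T$-derivatives are bounded.

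We have $e_a\Omega=2z_a$, so the coefficient of $\partial_\Omega W$ in the Bianchi system is $-2Q(z)$. This is invertible on the range of $1-\Pi$. On the range of $\Pi$ we use $\Pi Q^a\Pi=\ell^a\Pi$ and $\ell^ae_a\Omega=-2\Omega/(z^0+|\vec z|)$. Modulo flat terms, the equations become
$$\begin{aligned}\partial_\Omega W'&=a^\alpha\mathcal T_\alpha W+aW,\\ (-2\Omega\partial_\Omega+c^\alpha\mathcal T_\alpha)W''&=\tilde a^\alpha\mathcal T_\alpha W'+\tilde aW,\\ S(\omega,\beta)&=a'W .\end{aligned}$$
All coefficients are smooth functions of $(\tau,y,\omega,\beta)$, the $c^\alpha$ are scalars, and $c^0$ is bounded below.

We show that $\partial_\Omega^j\mathcal T^I(\omega,\beta,W)$ is bounded, by induction on $j$ and, for fixed $j$, on $|I|$. For $j=0$ only $W''$ remains to be treated. For $j\ge1$, the first equation bounds $\partial_\Omega^j\mathcal T^IW'$ for all $I$.

Apply $\partial_\Omega^j\mathcal T^I$ to the other two equations. Let $u$ collect the derivatives $\partial_\Omega^j\mathcal T^I(\omega,\beta,W'')$ with the given $j$ and $|I|$. Each term of the Leibniz expansion contains at most one factor from $u$, and its other factors are already bounded. So the components of $u$ solve transport equations with right sides $O(1+|u|)$.

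Along backward characteristics $\tau$ decreases and $\Omega$ increases. These curves end on $\{\tau=0\}$, where $u$ is bounded by Proposition 2.2, or on the inner edge of the collar. Gronwall's inequality on $\{\Omega\ge\Omega_1\}$ bounds $u$ uniformly as $\Omega_1\to0$. ∎

Under these hypotheses, $\sigma$ is a smooth coframe up to $x=0$, by (2.1) and (2.6). So $g$ is a smooth Lorentzian metric there. Since $g(d\Omega,d\Omega)=-4\Omega$, the boundary is null. Together with the smoothness of $W$, this says that it is a smooth null infinity.

## 6. Proofs of main theorems

Take $n=100$. We first note that (2.6) and a bound for $\mathbf A$ imply the $C^1$ bound needed in Proposition 2.3. On $\mathcal M_{T,\rho_1}$, they bound the derivatives of $B,W,\Phi,U$ tangent to $H_\rho$. The $S$-derivatives are then bounded by (2.4), Lemma 3.1(e) and the Klein–Gordon equation. The first derivatives of $\omega,\sigma$ solve linear ODEs along $S$. So it suffices to close a continuity argument in $T$, uniformly in $\rho_1$.

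### 6.1. Large data

*Proof of Theorem 2.* Choose $C_0$ so that (2.6) holds at $\tau=0$ with $C_0/2$ in place of $C_0$. On $\mathcal M_{T,\rho_1}$ with $T\le1$, assume (2.6) and
$$\mathbf G_n(\delta)+\mathbf M_n(\delta)\le C_1 .$$
These hold for very small $T$ if $C_1$ is a large multiple of $1+\mathbf D_n$.

Lemma 4.1 bounds $\mathbf A$ in terms of $C_1$. Choose $\gamma$ accordingly in Proposition 4.4(a). For $T\le1/\gamma$, the weights for $\gamma$ and $\delta$ differ by a factor of at most $e$. Hence $\mathbf G_n(\delta)+\mathbf M_n(\delta)\le C\mathbf D_n$, with $C$ independent of $C_1$. This improves the second assumption if $C_1>2C\mathbf D_n$.

By (2.3), (2.4) and (3.5), $\omega$ and $e^\tau\sigma$ differ from their initial values by at most $C_*T$. This improves (2.6) for small $T$.

We obtain a $T>0$ that is independent of $\rho_1$. By uniqueness the solutions for different $\rho_1$ agree, and they define a solution on $[0,T]\times\Sigma^\circ$. It is a development of the data, because $\tau$ and $\rho$ are time functions and each $\mathcal M_{T,\rho_1}$ is compact. Now apply Proposition 5.1. ∎

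### 6.2. Small data

*Proof of Theorem 3.* Fix $C_0$ using the flat model. On $\mathcal M_{T,\rho_1}$, assume (2.6) and $\mathbf A+\sup|\omega|\le\varepsilon^{1/2}$. These hold for very small $T$. Proposition 4.4(b) and Lemma 4.1 give
$$q_l\lesssim\varepsilon e^{-\tau/2},\qquad \|x^{1/2}w_l\|_{2,\infty}\lesssim\varepsilon,\qquad \psi_j\lesssim\varepsilon e^{\delta\tau}x^{(n-j)/2-2}\quad(j\le n-2). \tag{6.1}$$
Integrating (2.3) and (2.4), we find that $\omega$ and $e^\tau\sigma$ stay within $O(\varepsilon)$ of their initial values.

It remains to remove the growth of $\psi_j$ for $j\le l$. Following [Kla85], we treat (4.1), with $\Psi=\rho^{3/2}L^j\Phi$, as an ODE along $S$. The operator $\rho^{-2}\Delta_h$ is the trace of $P^\perp P^\perp$, so (3.1) gives $|\rho^{-2}\Delta_h\Psi|\lesssim e^{-2\tau}\psi_{j+2}$. Together with (3.8) and (6.1), this yields
$$\big|S\big(|\Psi'|^2+m^2|\Psi|^2\big)^{1/2}\big|\lesssim x^{-1/2}e^{-\tau}\psi_{j+2}+q_l\psi_j\lesssim\varepsilon e^{(\delta-1/2)\tau}x^{(n-j)/2-4}.$$
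The right side is integrable in $\tau$. Moreover, $\rho^{-1}|D\Psi|_h\lesssim e^{-\tau}x^{1/2}\psi_{j+1}$. Thus $\psi_j\lesssim\varepsilon x^{(n-j)/2-4}$ for $j\le l$, and $\mathbf A+\sup|\omega|\lesssim\varepsilon$.

This closes the continuity argument. The solution exists for all $\tau\geq 0$, and Proposition 5.1 applies on every finite interval.

*Geodesic completeness.* By (4.2), the second fundamental form of $H_\rho$ is positive. So $\ddot\rho\le0$ along every future causal geodesic. On a bounded parameter interval, $\rho$ and $\dot\rho$ are therefore bounded. Since $\{\tau\ge0,\rho\le\rho_1\}$ is compact, and $\dot\rho$ controls the velocity of a causal curve there, the geodesic can be continued.

*Endpoints of null geodesics.* Let $\zeta$ be a future null geodesic, $p=\theta(\dot\zeta)$ and $a=-\langle\xi,p\rangle$. Causality and (2.6) give $|\dot y|\lesssim\dot\tau$. Hence
$$|\omega(\dot\zeta)|\lesssim\varepsilon\dot\tau,\qquad |\beta(\dot\zeta)|\lesssim\varepsilon e^{\tau/2}\dot\tau .$$
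The equations $\dot p=-\omega(\dot\zeta)p$ and $\dot a=\langle\beta(\dot\zeta),p\rangle$ give, with constants depending on $\zeta$,
$$e^{-C\varepsilon\tau}\lesssim p^0\lesssim e^{C\varepsilon\tau},\qquad a\lesssim e^{(1/2+C\varepsilon)\tau}.$$
By (2.1) and $\sigma=\Omega\Lambda\theta$,
$$\dot z^0=\Omega(p^0-2az^0)+O(\varepsilon z^0\dot\tau).$$
If $\tau\to\infty$ along $\zeta$, the bracket is eventually positive. Then $z^0\gtrsim e^{-C\varepsilon\tau}$, contradicting $z^0\approx e^{-\tau}$. So $\tau$ is bounded. Since $|\dot y|\lesssim\dot\tau$ and $\zeta$ is inextendible, it converges to a point of $\mathscr I$.

*Completeness of $\mathscr I$.* On $\mathscr I$ we have $\nabla\Omega=2S$ and $\nabla\nabla\Omega=-2g$. Replace $(g,\Omega)$ by $(e^{2\tau}g,e^\tau\Omega)$. The new conformal factor has vanishing Hessian on $\mathscr I$, and its gradient there is $2e^{-\tau}\partial_\tau$. So $e^\tau/2$ is a Bondi time, and it tends to infinity along every generator. ∎

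### 6.3. The Cauchy problem

*Proof of Theorem 1.* We reduce to Theorem 3 as in [CD02]. The Schwarzschild mass $M_0$ is $O(\varepsilon)$. Let $r_*$ be the tortoise coordinate, normalized so that $r_*=r+O(\varepsilon\log r)$. By domain of dependence, the development contains the Schwarzschild region $\mathcal X=\{r_*>|t|+2\}$. By Cauchy stability [Rin09], it also contains $\{|t|\le5,\ r\le10\}$, where it tends to Minkowski space in $C^{k_0}$ as $\varepsilon\to0$, provided that $k$ is large.

In $\mathcal X$, put $u=t-r_*$ and $\bar t=u+r$. In the coordinates $(\bar t,r,\vartheta)$, the metric is the Minkowski metric plus $(2M_0/r)du^2$. Interpolate between these coordinates and the interior ones over $4\le r\le5$, and let
$$\Sigma_+=\big\{\bar t=(r^2+\tfrac14)^{1/2}-3\big\}.$$
This is a translate of the model hyperboloid, and it lies in $\mathcal X$ for $r\ge4$. The function $\bar\Omega$ is a smooth positive multiple of $1/r$ near its boundary, and $\bar\Omega^2(2M_0/r)du^2$ is smooth there and $O(\varepsilon)$. The Schwarzschild Weyl tensor vanishes at the boundary, and $\phi=0$ near it. So $\Sigma_+$ carries smooth hyperboloidal data, which are as small as Theorem 3 requires.

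Apply Theorem 3 to the future of $\Sigma_+$, and to the past of the analogous hypersurface $\Sigma_-$ with time reversed. The points that are neither to the future of $\Sigma_+$ nor to the past of $\Sigma_-$ lie in $\mathcal X$. By local uniqueness, the three pieces form one globally hyperbolic development.

The conformal boundaries fit together smoothly. Indeed, near $\partial\Sigma_+$ the spacetime is Schwarzschild. There $\Omega=e^f\bar\Omega$, where $f$ solves the equation obtained by dividing $g(d\Omega,d\Omega)=-4\Omega$ by $\bar\Omega$. This is a smooth first order equation for which $\Sigma_+$ is noncharacteristic. The coordinates $(\tau,y)$ come from the flow of $\nabla\Omega/2$. So they and $\Omega$ are smooth on the Schwarzschild completion, and a partition of unity gives a global conformal factor.

Finally, a future causal geodesic either enters the future of $\Sigma_+$, where Theorem 3 applies, or eventually stays in $\mathcal X$. In the second case it is complete, and if it is null it ends on the Schwarzschild part of $\mathscr I^+$, because $r\gg|M_0|$ in $\mathcal X$. The same holds toward the past. The development is thus causally geodesically complete, hence maximal, and asymptotically simple. The generators of $\mathscr I^\pm$ are complete at one end by Theorem 3, and at the other because they are Schwarzschild generators. ∎
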